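\documentclass[12pt]{article}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{assumption}[theo]{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bD}{\mathbf D}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\polylog}{polylog}

\title{Linear convergence is optimal for incremental\\ least squares algorithms with small memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

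\begin{document}
\maketitle

\begin{abstract}
Incremental methods are attractive for large data sets because they read one data point at a time and store only a few vectors. We ask how fast such a method can converge on a least squares problem if the only restriction is the number $S$ of bits that it keeps between steps. The method may choose its order adaptively, revisit data, use randomness and perform arbitrary computations. Sharan, Sidford and Valiant asked whether limited memory has any cost in this model. We show that it does. For systems of $n$ equations in $n$ unknowns with bounded condition number, relative error $\eps$ requires $\Omega\big(n\min\{\log(1/\eps),\log n/\log(3S/n)\}\big)$ steps. When $S=n\polylog n$, this matches the linear rate of first-order methods for $\eps\ge n^{-1/\log\log n}$, and it is within a factor $\log\log n$ of that rate for polynomially small $\eps$. We also prove the bound $\Omega\big(n\min\{\sqrt{\log(1/\eps)},\log(n^2/S)\}\big)$, so no method with $o(n^2)$ bits attains every accuracy in a fixed number of passes. The main proof follows the volume spanned by the outputs of coupled copies of the method.
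\end{abstract}

\section{Introduction}
\label{sec-intro}

The subject of this paper is the least squares problem
\begin{equation}\label{pbm}
\min_{x\in\R^n} f(x)=\sum_{i=1}^m f_i(x),\qquad f_i(x)=\tfrac12\big(\langle a_i,x\rangle-b_i\big)^2 .
\end{equation}
We write $A$ for the matrix with rows $a_i$, $b$ for the vector with entries $b_i$, and $x^*$ for the minimizer. Problem \eqref{pbm} is the basic example of a finite sum in estimation and learning. When the data do not fit in fast memory, it is solved by \emph{incremental} methods, which access one component $f_i$ per step.

The best understood methods of this kind converge linearly. The incremental aggregated gradient (IAG) method of Blatt \emph{et al.}~\cite{BHG} keeps the last gradient seen from each component. G\"urb\"uzbalaban, Ozdaglar and Parrilo \cite{GOP} gave the first explicit linear rate for it, valid for every order with bounded delays, and Vanli \emph{et al.}~\cite{VGO} improved that rate. Random orders lead to the SAG and SAGA methods \cite{SAG,SAGA} and to the randomized Kaczmarz method \cite{SV}. On problem \eqref{pbm} all of these store $O(m+n)$ numbers, and their guarantees for accuracy $\eps$ are proportional to $\log(1/\eps)$.

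A second class of methods is faster and needs more memory. Recursive least squares solves \eqref{pbm} in a single pass \cite{Ber}, and incremental Newton and quasi-Newton methods converge superlinearly on general smooth sums \cite{RK,MER}. They store at least one $n\times n$ matrix. This raises the question of whether linear convergence is a real limit for methods with small memory, or whether a better update rule and a better order could overcome it.

The known lower bounds do not answer this question. Oracle bounds for finite sums \cite{AB,LZ,WS} rely on the fact that a query reveals little about a component. They cannot show that \eqref{pbm} needs more than $m$ steps, since one access reveals a component completely. Memory bounds for general convex optimization \cite{MSSV,MNS} also rely on a restrictive oracle. For least squares, Dagan, Kur and Shamir \cite{DKS} showed that a single pass requires $\Omega(n^2)$ bits. Sharan, Sidford and Valiant \cite{SSV} showed that a learner with $n^2/4$ bits needs $\Omega(n\log\log(1/\eps))$ \emph{fresh} Gaussian examples for small $\eps$, and a recent preprint \cite{OAI} raises this to $\Omega(n\log(1/\eps))$. In these results an example is never seen twice, and the method has no say in what it sees next. Section 1.1 of \cite{SSV} poses the problem in which $O(n)$ examples sit in read-only memory and each download is charged. It asks for any nontrivial gap between limited and unlimited memory in that setting. To our knowledge none has been proved.

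In this paper we establish such a gap, and we determine its order when the memory is nearly linear. Let $S\ge n$ be the number of bits that the method keeps between steps. There are three results.

First, on square systems whose singular values lie in $[1,7]$, every method needs
\begin{equation}\label{intro-1}
\Omega\Big(n\min\Big\{\log\frac1\eps,\ \frac{\log n}{\log(3S/n)}\Big\}\Big)
\end{equation}
steps to reach relative error $\eps$ (Theorem \ref{thm-linear}). A cyclic iteration with $O(n\log(n/\eps))$ bits needs $O(n\log(1/\eps))$ steps on these systems. Thus, in high dimension, no update rule and no order improves on the linear rate by more than a constant factor. Second, the same bound holds for regression with $2n$ isotropic Gaussian examples and noise of size $\eps$ (Theorem \ref{thm-regression}). Third, on the square systems every method needs
\begin{equation}\label{intro-2}
\Omega\Big(n\min\Big\{\sqrt{\log\frac1\eps},\ \log\frac{n^2}{S}\Big\}\Big)
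\end{equation}
steps (Theorem \ref{thm-subquadratic}). So the number of passes is unbounded as $\eps\to0$ and $n\to\infty$ whenever $S=o(n^2)$, while one pass suffices with $O(n^2\log(n/\eps))$ bits.

The freedom to choose the order makes our model that of unrestricted branching programs, and the two standard tools for that model do not apply directly. The method of Borodin and Cook \cite{BC}, which Abrahamson \cite{Abr} used for linear algebra, needs the memory to be smaller than the output. Here the memory can hold many copies of the output. The method of \cite{BRS,Ajt,BSSV} shows that no large product set of inputs has a common answer. Here such sets exist, because a proposed solution can be checked one row at a time.

Our proof of \eqref{intro-1} builds on an idea of Viola and Wigderson \cite{VW} for multiparty pointer jumping. They remove the first message of a protocol by running the remaining messages on many related inputs and guessing the message that these runs share. We construct the related inputs by resampling columns of $A$, and we control the runs with a determinant. This loses only a constant factor in accuracy per message, even for events of exponentially small probability, which is what allows us to handle adaptive orders. The proof of \eqref{intro-2} combines an argument of Alon and Maass \cite{AM} with an affine isoperimetric inequality \cite{BS,Gri,Gar}.

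Section \ref{sec-model} defines the class of methods. Section \ref{sec-linear} introduces the random problems and proves \eqref{intro-1}. Section \ref{sec-subquadratic} proves \eqref{intro-2}, using a lemma whose proof is in Appendix \ref{app}. Section \ref{sec-discussion} lists what remains open.

\paragraph{Notation} The symbol $\|\cdot\|$ is the Euclidean norm of a vector or the operator norm of a matrix, and $\|\cdot\|_F$ is the Frobenius norm. We write $[m]=\{1,\dots,m\}$, and $A_J$ for the rows of $A$ indexed by $J\subset[m]$. Logarithms are natural. The letters $c$ and $C$ denote positive absolute constants whose values may change from line to line.

\section{Incremental methods with bounded memory}
\label{sec-model}

A \emph{method with $S$ bits and $T$ steps} has a state $z^\tau\in\{0,1\}^S$ and a random seed $\omega$ that is independent of the data. Starting from $z^0=0$, it iterates
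\begin{align}
i_\tau&=\iota_\tau(z^{\tau-1},\omega)\in[m],\label{iter-order}\\
z^\tau&=\phi_\tau(z^{\tau-1},a_{i_\tau},b_{i_\tau},\omega),\qquad \tau=1,\dots,T,\label{iter-state}
\end{align}
and returns $\hat x=\phi_{\rm out}(z^T,\omega)\in\R^n$. The maps $\iota_\tau$, $\phi_\tau$ and $\phi_{\rm out}$ are arbitrary Borel maps. The seed, the step counter and the scratch space used within a step are free. We assume throughout that $S\ge n$.

Rule \eqref{iter-order} covers cyclic, shuffled, randomly sampled and data-dependent orders. Rule \eqref{iter-state} covers gradient, proximal, momentum and limited-memory quasi-Newton updates in finite precision. For example, $\nabla f_i(x)$ is a scalar multiple of $a_i$, so the state of IAG or SAG consists of the iterate, the aggregated gradient and $m$ scalars. Our bounds hold for each value of the seed, and we therefore treat methods as deterministic in the proofs.

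\section{Lower bound analysis}
\label{sec-linear}

\subsection{Preliminaries}

We call a random matrix \emph{shifted Gaussian} if its entries are independent normal variables with variance $1/n$ and arbitrary means. If $A$ is shifted Gaussian and $[V,V_\perp]$ is a fixed orthogonal matrix, then $AV$ and $AV_\perp$ are independent and shifted Gaussian. If the means are zero and the size is $p\times q$ with $p\ge q$, then each of the inequalities
\begin{equation}\label{gauss-sv}
\sigma_{\max}\le\frac{\sqrt p+\sqrt q}{\sqrt n}+s,\qquad \sigma_{\min}\ge\frac{\sqrt p-\sqrt q}{\sqrt n}-s
\end{equation}
for the extreme singular values fails with probability at most $e^{-ns^2/2}$ \cite[Theorem II.13]{DS}.

\begin{assumption}\label{assum}\textbf{(Random square systems)}
We have $m=n$, $A=M+G$ and $b=g$. Here $M$ is a fixed matrix with $\|M\|\le4$, known to the method, and $[G,g]$ has independent $N(0,1/n)$ entries.
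\end{assumption}

The matrix $A$ is almost surely invertible, and $x^*=A^{-1}b\ne0$. By \eqref{gauss-sv}, for $n\ge5$ the event
\begin{equation}\label{event}
\mathcal E=\{\|[G,g]\|\le3\}
\end{equation}
has probability at least $1-e^{-n/4}$. On $\mathcal E$ we have $\|[A,-b]\|\le7$. The main case is $M=4I$. Then the singular values of $A$ lie in $[1,7]$ on $\mathcal E$, so the Hessian of $f$ has condition number at most $49$.

We use the following facts about positive semidefinite $q\times q$ matrices $F$ and $F'$:
\begin{gather}
\det(I+F+F')\le\det(I+F)\det(I+F'),\label{det-sub}\\
\det(I+F)\le(1+\tr F/q)^q,\qquad \det(I+sF)\le s^q\det(I+F)\quad(s\ge1).\label{det-amgm}
\end{gather}
In addition, if $H$ is positive definite and $D$ is square, then
\begin{equation}\label{det-mix}
\det(I+D^\top D)\le\det(I+H^{-1})\det(I+D^\top HD).
\end{equation}
Indeed, the left side is at most $\det(I+H^{-1}+DD^\top)=\det(I+H^{-1})\det\big(I+D^\top(I+H^{-1})^{-1}D\big)$, and $(I+H^{-1})^{-1}\preceq H$.

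\begin{lemm}\label{lem-moment}
Let $n\ge32$ and $\nu>0$. Let $y_1,\dots,y_q$ be the columns of a $p\times q$ shifted Gaussian matrix, and let $\cB\subset\R^p$ be a subspace with $p-\dim\cB-q\ge\nu+n/8$. Then
\[
\E\prod_{i=1}^q\dist\big(y_i,\cB+\spn(y_1,\dots,y_{i-1})\big)^{-\nu}\le4^{\nu q}.
\]
\end{lemm}

\begin{proof}
Given the earlier columns, $n$ times the square of the $i$-th distance is a noncentral chi-square variable with $\ell\ge\nu+n/8$ degrees of freedom. It stochastically dominates $\chi^2_\ell$. We have $\Gamma(a+s)\ge(a-1)^s\Gamma(a)$ for $a>1$ and $s\ge0$. Taking $a=(\ell-\nu)/2$, so that $a-1\ge n/32$, gives
\[
\E(\chi_\ell^2/n)^{-\nu/2}=\Big(\frac n2\Big)^{\nu/2}\frac{\Gamma((\ell-\nu)/2)}{\Gamma(\ell/2)}\le16^{\nu/2}.
\]
Now integrate out the columns from last to first.
\end{proof}

\subsection{Bounding the residual}
\label{subsec-residual}

In this subsection $n\ge32$ and $n\le m\le2n$. We set
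\[
\nu=m-n/2,\qquad r=\lceil2S/n\rceil .
\]
Thus $\nu\le3n/2$ and $2\le r\le3S/n$.

We first study methods that read the rows in prescribed batches. A \emph{$t$-batch protocol} for a matrix $A\in\R^{m\times d}$ has fixed sets $J_1,\dots,J_t\subset[m]$, each of size at most $n/4$. The sets may overlap in any way. For $s=1,\dots,t$, the protocol writes a message $\pi_s$ that is a Borel function of $A_{J_s}$ and $\pi_1,\dots,\pi_{s-1}$. Its output is a matrix $X\in\R^{d\times j}$ determined by $\pi_1,\dots,\pi_t$.

Let $\cB\subset\R^m$ be a subspace, thought of as the span of some right-hand sides, and let $P$ be the orthogonal projector onto $\cB^\perp$. We measure the quality of the output by
\begin{equation}\label{def-score}
\Psi_\cB(A,X)=\det(I+X^\top X)^{\nu/2}\;\one\big\{\|A\|\le7,\ \|PAX\|_F^2\le j\big\}.
\end{equation}
This is large when the columns of $X$ span a large volume although $A$ maps them close to $\cB$. For $j=1$, an approximate solution of $Ax=b$ with relative residual $\delta$ can be rescaled to have a score of about $\delta^{-\nu}$.

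The next lemma is the heart of the paper. Its bound does not involve the message length. The idea is as follows. The first batch misses most rows. We resample a few columns on those rows and obtain $r$ matrices that produce the same first message. Guessing that message is cheap when its cost is shared among $r$ runs. The outputs of the runs together solve one system with $r$ times as many right-hand sides, and they use one batch fewer.

\begin{lemm}\label{lem-key}
Let $t\ge0$, $j\ge1$ and $d$ be integers with $jr^t\le n/16$ and $n-j\le d\le n$. Let $A\in\R^{m\times d}$ be shifted Gaussian, and let $\cB$ be a fixed subspace with $\dim\cB\le2j$. Then every $t$-batch protocol with messages of $jS$ bits and output $X\in\R^{d\times j}$ satisfies
\[
\E\,\Psi_\cB(A,X)\le e^{13(t+1)nj}.
\]
\end{lemm}

\begin{proof}
We use induction on $t$. If $t=0$, then $X$ is a constant. In an orthonormal basis of $\cB^\perp$, the matrix $PAX$ has $m-\dim\cB\ge\nu$ independent Gaussian rows with covariance $X^\top X/n$. Whatever its mean, such a row $z$ satisfies $\E e^{-n\|z\|^2/2}\le\det(I+X^\top X)^{-1/2}$. Hence
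\[
\Prob\big(\|PAX\|_F^2\le j\big)\le e^{nj/2}\,\E e^{-n\|PAX\|_F^2/2}\le e^{nj/2}\det(I+X^\top X)^{-\nu/2},
\]
which proves the claim for $t=0$. Now let $t\ge1$ and put $q=jr$.

\emph{Step 1: choosing the columns to resample.} By the usual volume argument, the set of $d\times j$ matrices with orthonormal columns has a $\frac12$-net $\mathcal N$ in the operator norm, contained in that set, with $|\mathcal N|\le5^{dj}$. Given $X$, choose $U$ in the set with $X=UU^\top X$, and $V\in\mathcal N$ with $\|V-U\|\le\frac12$. Then $\|V^\top U-I\|\le\frac12$, and so $X^\top X\preceq4X^\top VV^\top X$.

Define $\Psi_V$ as in \eqref{def-score}, with $X^\top VV^\top X$ in place of $X^\top X$ in the determinant. By \eqref{det-amgm}, $\Psi_\cB\le2^{\nu j}\sum_{V\in\mathcal N}\Psi_V$. There is therefore a fixed $V$ with
\begin{equation}\label{step1}
\E\,\Psi_\cB(A,X)\le2^{\nu j}\,5^{nj}\,\E\,\Psi_V(A,X).
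\end{equation}
Complete $V$ to an orthogonal matrix $[V,V_\perp]$, and put $Y=AV$ and $A'=AV_\perp$. These two matrices are independent.

\emph{Step 2: coupled runs.} Let $Y^1,\dots,Y^r$ be copies of $Y$ that coincide on the rows $J_1$, are independent on the rows $J=[m]\setminus J_1$, and are jointly independent of $A'$. Put
\[
A^h=A'V_\perp^\top+Y^hV^\top\quad(h=1,\dots,r),\qquad \bY=[Y^1,\dots,Y^r]\in\R^{m\times q},
\]
and let $X^h$ be the output of the protocol on $A^h$. Each $A^h$ has the law of $A$. Given $A'$ and the common rows $Y^1_{J_1}$, the matrices $A^h$ are independent and identically distributed. Jensen's inequality gives
\begin{equation}\label{step2}
\big(\E\,\Psi_V(A,X)\big)^r\le\E\prod_{h=1}^r\Psi_V(A^h,X^h).
\end{equation}
All $r$ runs have the same first message $\pi_1$, because the matrices $A^h$ agree on $J_1$.

\emph{Step 3: a protocol with one batch fewer.} Fix a value of $\bY$ and a string $\mu\in\{0,1\}^{jS}$. Row $i$ of every $A^h$ is then a known function of row $i$ of $A'$. We define a protocol for $A'$ with batches $J_2,\dots,J_t$. It carries out the $r$ runs side by side, using $\mu$ as the first message of each. Its messages have $qS$ bits. It applies $V_\perp^\top$ to the $r$ outputs and returns them as the column blocks of a matrix $X_\mu\in\R^{(d-j)\times q}$. On the event $\pi_1=\mu$,
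\[
X_\mu=[V_\perp^\top X^1,\dots,V_\perp^\top X^r].
\]
Let $\cB'$ be the sum of $\cB$ and the column space of $\bY$. We have
\[
\dim\cB'\le2j+q\le2q,\qquad n-q\le d-j\le n,\qquad qr^{t-1}\le n/16 .
\]
Since $A'$ is independent of $\bY$, the induction hypothesis yields
\begin{equation}\label{step3}
\E\big[\Psi_{\cB'}(A',X_\mu)\,\big|\,\bY\big]\le e^{13tnq}.
\end{equation}

\emph{Step 4: comparing the scores.} Suppose that $\pi_1=\mu$ and that all $r$ factors on the right of \eqref{step2} are nonzero. Let $\bD$ be the block diagonal matrix with blocks $V^\top X^1,\dots,V^\top X^r$. The product of the factors is then $\det(I+\bD^\top\bD)^{\nu/2}$. Put
\[
W=[PA^1X^1,\dots,PA^rX^r]=PA'X_\mu+P\bY\bD,\qquad H=\bY^\top P\bY .
\]
We have $\|W\|_F^2\le q$ and $\|A'\|\le7$. We also have $\tr H\le49q$, because $\|Y^h\|\le7$. The projector onto $(\cB')^\perp$ maps $A'X_\mu$ and $W$ to the same matrix. Hence the indicator in $\Psi_{\cB'}(A',X_\mu)$ equals one.

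From $P\bY\bD=W-PA'X_\mu$ we get $\bD^\top H\bD\preceq2W^\top W+98X_\mu^\top X_\mu$. By \eqref{det-sub} and \eqref{det-amgm},
\[
\det(I+\bD^\top H\bD)\le3^q\,98^q\det(I+X_\mu^\top X_\mu),\qquad \det(I+H^{-1})\le\frac{50^q}{\det H}.
\]
Here $H$ is almost surely invertible, as Step 5 shows. With \eqref{det-mix}, these inequalities give
\begin{equation}\label{step4}
\one\{\pi_1=\mu\}\prod_{h=1}^r\Psi_V(A^h,X^h)\le14700^{\nu q/2}\,(\det H)^{-\nu/2}\,\Psi_{\cB'}(A',X_\mu).
\end{equation}
This holds almost surely, since the left side is zero in the cases we excluded.

\emph{Step 5: the new right-hand sides are spread out.} The number $(\det H)^{1/2}$ is the product, over the columns of $\bY$, of the distance from each column to the span of $\cB$ and the earlier columns. These distances can only decrease when all vectors are restricted to the coordinates in $J$. The matrix $\bY_J$ is shifted Gaussian, and
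\[
|J|-\dim\cB-q\ge m-n/4-2q\ge\nu+n/8 .
\]
Lemma \ref{lem-moment} therefore gives $\E(\det H)^{-\nu/2}\le16^{\nu q/2}$.

We now take expectations in \eqref{step4}, first over $A'$ using \eqref{step3} and then over $\bY$. Summing over $\mu$ and using \eqref{step2}, we obtain
\[
\big(\E\,\Psi_V(A,X)\big)^r\le2^{jS}\,235200^{\nu q/2}\,e^{13tnq}.
\]
Take $r$-th roots and apply \eqref{step1}. As $S/r\le n/2$ and $\nu\le3n/2$,
\[
\frac{\log\E\,\Psi_\cB(A,X)}{nj}\le13t+\tfrac32\log2+\log5+\tfrac12\log2+\tfrac34\log235200\le13(t+1).\qedhere
\]
\end{proof}

We next allow the order to depend on the data. There are exponentially many possible sequences of batches, but Lemma \ref{lem-key} is strong enough to absorb a sum over all of them.

\begin{prop}\label{prop-residual}
Let $k\ge1$ be an integer with $(3S/n)^{8k}\le n$. Let $A\in\R^{m\times n}$ be shifted Gaussian and let $b$ be fixed. For every method with $S$ bits and at most $kn$ steps, and every $\delta>0$,
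\[
\Prob\big(\|A\|\le7,\ \hat x\ne0,\ \|A\hat x-b\|\le\delta\|\hat x\|\big)\le e^{85kn}\,\delta^{\,m-n/2}.
\]
\end{prop}

\begin{proof}
Split the steps into $t=5k$ consecutive groups, possibly empty, of at most $\lfloor n/4\rfloor$ steps each. Call the list of the $t$ sets of rows read in these groups the \emph{pattern} of the run. There are at most $2^{mt}$ patterns.

For each pattern $(J_1,\dots,J_t)$, define a $t$-batch protocol as follows. In batch $s$ it simulates the $s$-th group of steps, starting from the state recorded in the previous message, and writes the resulting state. If the method asks for a row outside $J_s$, it writes zeros. From the last message it computes $\hat x$ and returns $X=\hat x/(\delta\|\hat x\|)$, or $X=0$ if $\hat x=0$.

Take $j=1$ and $\cB=\spn(b)$. If the event in the statement occurs and the run has this pattern, then $\|PAX\|\le1$ and $\Psi_\cB(A,X)\ge\delta^{-\nu}$. Since $r^t\le(3S/n)^{5k}\le n/27$, Lemma \ref{lem-key} bounds the probability of this by $e^{13(t+1)n}\delta^\nu$. Finally, $2^{mt}e^{13(t+1)n}\le e^{85kn}$.
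\end{proof}

\subsection{Optimality of the linear rate}

A small error implies a small residual, so Proposition \ref{prop-residual} bounds the accuracy that can be reached in $k$ passes.

\begin{theo}\label{thm-linear}
Suppose that Assumption \ref{assum} holds, and let $k\ge1$ be an integer with $(3S/n)^{8k}\le n$. Every method with $S$ bits and at most $kn$ steps satisfies
\[
\Prob\big(\|\hat x-x^*\|\le e^{-175k}\|x^*\|\big)\le2e^{-n/4}.
\]
Consequently, a method that reaches relative error $\eps\in(0,1)$ with probability at least $1/2$ takes
\[
T\ge n\Big\lfloor c\,\min\Big\{\log\frac1\eps,\ \frac{\log n}{\log(3S/n)}\Big\}\Big\rfloor
\]
steps.
\end{theo}

\begin{proof}
Let $\eps_k=e^{-175k}$. On the event $\mathcal E$ of \eqref{event}, the inequality $\|\hat x-x^*\|\le\eps_k\|x^*\|$ implies $\|\hat x\|\ge\|x^*\|/2>0$ and
\[
\|A\hat x-b\|\le7\eps_k\|x^*\|\le14\eps_k\|\hat x\|.
\]
Condition on $b$, which is independent of $A$, and apply Proposition \ref{prop-residual} with $m=n$. The probability in question is at most
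\[
e^{-n/4}+\big(14e^{170k}\eps_k\big)^{n/2}\le2e^{-n/4}.
\]
For the second statement, take $c=1/175$ and let $k$ be the integer part shown there. There is nothing to prove if $k=0$. Otherwise $(3S/n)^{8k}\le n$ and $\eps\le\eps_k$, so the first statement rules out $T\le kn$.
\end{proof}

The same proposition applies to the standard statistical model of regression. In the next theorem, multiplying the data by $\sqrt n$ gives examples $a_i\sim N(0,I)$ and label noise with standard deviation $\eps$.

\begin{theo}\label{thm-regression}
Let $m=2n$ and $b=Ax^\natural+\eps\xi$, where all entries of $A$, $x^\natural$ and $\xi$ are independent $N(0,1/n)$ variables. Let $k\ge1$ be an integer with $(3S/n)^{8k}\le n$, and let $0<\eps\le e^{-Ck}$. Every method with $S$ bits and at most $kn$ steps satisfies
\[
\Prob\big(\|\hat x-x^\natural\|\le10\eps\big)\le Ce^{-cn}.
\]
By contrast, the least squares solution satisfies $\|x^*-x^\natural\|\le10\eps$ with probability at least $1-Ce^{-cn}$.
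\end{theo}

\begin{proof}
By \eqref{gauss-sv}, the following holds with probability at least $1-Ce^{-cn}$: the singular values of $A$ lie in $[\frac15,3]$, $\|\xi\|\le2$, and $\frac12\le\|x^\natural\|\le2$. This event gives the claim about $x^*$.

We may assume $\eps\le1/40$. If the same event occurs and $\|\hat x-x^\natural\|\le10\eps$, then $\|\hat x\|\ge\frac14$ and $\|A\hat x-b\|\le32\eps$. Hence $(A,b)$ lies in the set
\[
\mathcal F=\big\{\sigma_{\min}(A)\ge\tfrac15,\ \|A\|\le3,\ \|b\|\le7,\ \hat x\ne0,\ \|A\hat x-b\|\le128\eps\|\hat x\|\big\}.
\]
Let $\Prob_0$ be the law under which $b\sim N(0,I/n)$ is independent of $A$. Under $\Prob$, the conditional law of $b$ given $A$ is $N\big(0,(AA^\top+\eps^2I)/n\big)$. On $\mathcal F$, therefore,
\[
\frac{d\Prob}{d\Prob_0}\le\det(AA^\top+\eps^2I)^{-1/2}\,e^{n\|b\|^2/2}\le(5e^{25}/\eps)^n .
\]
Proposition \ref{prop-residual}, applied conditionally on $b$, gives $\Prob_0(\mathcal F)\le e^{85kn}(128\eps)^{3n/2}$. Thus $\Prob(\mathcal F)\le(e^{C'k}\eps)^{n/2}$ for an absolute constant $C'$, and it suffices to take $C\ge C'+2$.
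\end{proof}

\begin{rema}\label{rema-tight}\textbf{(A matching method)}
Let $M=4I$. On $\mathcal E$, the map $x\mapsto x+(b-Ax)/4$ has fixed point $x^*$ and contracts by the factor $3/4$. One cyclic pass evaluates it, one coordinate per step. With probability $1-O(e^{-cn})$ we also have $\|b\|\ge\frac12$, and then $\frac1{14}\le\|x^*\|\le3$. Rounding each coordinate to precision $\eps/(200\sqrt n)$ adds a total error of at most $\eps/50$. So $O(n\log(1/\eps))$ steps and $O(n\log(n/\eps))$ bits suffice.

For $n\log^2n\le S\le n\polylog n$ and large $n$, the optimal number of steps is therefore $\Theta(n\log(1/\eps))$ whenever $n^{-1/\log\log n}\le\eps\le c$. For $\eps=n^{-\Theta(1)}$ it lies between $\Omega(n\log n/\log\log n)$ and $O(n\log n)$.
\end{rema}

\begin{rema}\textbf{(Comparison with previous results)}
The bounds of \cite{SSV,OAI} allow memory of order $n^2$, but they use the independence of each new example from the current state. That independence is lost as soon as a row is read twice. Theorems \ref{thm-linear} and \ref{thm-regression} allow less memory and make no assumption on the order. Unlike the oracle bounds \cite{AB,LZ,WS}, they hold although each access reveals a whole component.
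\end{rema}

\begin{rema}\textbf{(Stronger methods and finite inputs)}
The proof restricts the memory only once every $\lfloor n/4\rfloor$ steps. It therefore covers block methods that load this many rows and process them with unlimited memory. The hardness also does not come from real-valued inputs. When $M=4I$, rounding the data to $O(\log(n/\eps))$ bits changes $x^*$ by at most $\eps\|x^*\|$ with high probability, and a method in our model can do this rounding itself.
\end{rema}

\section{Methods with subquadratic memory}
\label{sec-subquadratic}

The induction in Lemma \ref{lem-key} multiplies the number of columns by about $S/n$ for each batch. When $S=n^{1.9}$, for example, it gives nothing. In this range we use a different argument. We find two sets of rows between which the method switches only a few times, and we treat them as the inputs of two communicating parties. The first lemma is essentially due to Alon and Maass \cite{AM}; we include the short proof.

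\begin{lemm}\label{lem-AM}
Let $d_0$ be the largest power of two not exceeding $n/4$, and suppose that $d=d_0/2^{4k+1}\ge1$. For every sequence of at most $kn$ elements of $[n]$ there are disjoint sets $J_1,J_2\subset[n]$ of size $d$ with the following property. The sequence can be cut into at most $4k$ intervals, none of which contains elements of both sets.
\end{lemm}

\begin{proof}
At least $n/2$ indices occur at most $2k$ times. Start with two disjoint sets of $d_0$ such indices, and scan the sequence in phases. A phase is complete as soon as half of the elements of one current set have occurred in it. We keep that half, together with a half of the other set that did not occur in the phase. If the sequence ends during a phase, we keep a half of each set that did not occur in the phase, and stop.

A complete phase contains an occurrence of every surviving element of one of the two sets. Hence there are at most $4k$ complete phases, and the final sets have at least $d$ elements. Shrink them to size $d$. The phases are the required intervals, once the last incomplete phase, which contains no surviving element, is merged with the one before it.
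\end{proof}

The second lemma limits how accurately two parties can find a common null vector. As in round lower bounds for pointer chasing \cite{NW}, the proof shows that a message can take one party only a bounded distance past what the other already knows. It is given in Appendix \ref{app}.

\begin{lemm}\label{lem-two}
Let $1\le d\le n$ and $N=2d+1$. Let $B_1,B_2\in\R^{d\times N}$ be independent shifted Gaussian matrices, and let $B$ be the matrix obtained by stacking them. Party $i$ holds $B_i$. The parties alternately send $R$ messages of $w$ bits, where $R\ge2$ is even and party $1$ begins. The messages determine a vector $\hat u\in\R^N$. For $0<\eps<1$, the probability that $\|B\|\le7$ and some unit vector $\theta\in\ker B$ has $\dist(\theta,\R\hat u)\le\eps$ is at most
\[
\Big[e^{31}\,(n/d)^2\,2^{Rw/d^2}\,\eps^{1/(R+1)}\Big]^d .
\]
\end{lemm}

\begin{theo}\label{thm-subquadratic}
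Suppose that Assumption \ref{assum} holds, and let $k\ge1$ be an integer with $2^{16k}S\le n^2$. Every method with $S$ bits and at most $kn$ steps satisfies
\[
\Prob\big(\|\hat x-x^*\|\le e^{-455k^2}\|x^*\|\big)\le e^{-n/4}+e^{-\sqrt n}.
\]
Consequently, if $S\le n^2$, a method that reaches relative error $\eps\in(0,1)$ with probability at least $1/2$ takes
\[
T\ge n\Big\lfloor c\,\min\Big\{\sqrt{\log\frac1\eps},\ \log\frac{n^2}S\Big\}\Big\rfloor
\]
steps.
\end{theo}

\begin{proof}
Let $\eps_k=e^{-455k^2}$, and let $d$ be as in Lemma \ref{lem-AM}. Then
\[
d\ge n2^{-4k-4}\ge n2^{-8k}\ge\sqrt S\ge\sqrt n .
\]
Fix disjoint sets $J_1,J_2\subset[n]$ of size $d$. We bound the probability of the event that $\mathcal E$ occurs, the relative error is at most $\eps_k$, and the sequence $(i_\tau)$ has the property in Lemma \ref{lem-AM} for this pair.

The matrix $\tilde A=[A,-b]$ is shifted Gaussian and annihilates $\tilde x=(x^*,1)$. Condition on its rows outside $J_1\cup J_2$. Their common kernel contains $\tilde x$ and almost surely has dimension $N=2d+1$. Let the columns of $U$ be an orthonormal basis of this kernel, and put $B_i=\tilde A_{J_i}U$. Condition also on $\tilde A_{J_1\cup J_2}(I-UU^\top)$. The matrices $B_1$ and $B_2$ are then independent and shifted Gaussian, and party $i$ can reconstruct every row of $\tilde A$ except those of the other party.

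The parties simulate the method. Each runs it until it ends or asks for a row of the other party, and then sends the state and the step counter. Once the method has ended, they repeat the last message. A message fits in $w=2S$ bits. On the event under consideration, $R=4k+2$ messages suffice. The parties return $\hat u=U^\top(\hat x,1)$.

On that event $\|B\|\le7$, the vector $U^\top\tilde x$ lies in $\ker B$, and
\[
\|\hat u-U^\top\tilde x\|\le\eps_k\|x^*\|\le\eps_k\|U^\top\tilde x\|.
\]
So Lemma \ref{lem-two} bounds its probability. By Lemma \ref{lem-AM}, every run has the required property for some pair, and there are at most $(en/d)^{2d}$ pairs. Therefore
\[
\Prob\big(\mathcal E,\ \|\hat x-x^*\|\le\eps_k\|x^*\|\big)\le\Big[e^{33}(n/d)^4\,2^{Rw/d^2}\,\eps_k^{1/(R+1)}\Big]^d .
\]
We have $n/d\le2^{8k}$, $Rw/d^2\le12k$ and $R+1\le7k$. The bracket is thus at most $e^{33}2^{44k}e^{-65k}\le e^{-1}$, which proves the first statement. The second follows from it as in Theorem \ref{thm-linear}.
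\end{proof}

\begin{rema}\textbf{(First-order versus second-order memory)}
Let $M=4I$. With $O(n^2\log(n/\eps))$ bits, a method can store the rounded data and finish in one pass. With $n^{2-\delta}$ bits for a fixed $\delta>0$, Theorem \ref{thm-subquadratic} requires $\Omega(\sqrt{\log n})$ passes for $\eps=1/n$ and $\Omega(\log n)$ passes for $\eps=e^{-\log^2n}$. With $o(n^2)$ bits, the error after any fixed number $k$ of passes stays above $e^{-455k^2}$ as $n\to\infty$. This excludes Newton-type rates, under which the error is squared in every pass, if they are to hold uniformly in the dimension.
\end{rema}

\section{Discussion}
\label{sec-discussion}

We proved lower bounds for incremental least squares methods that restrict only the memory. With nearly linear memory and in high dimension, the factor $\log(1/\eps)$ in the guarantees for IAG, SAG and related methods cannot be removed by any update rule or any order. With any subquadratic memory, no fixed number of passes gives every accuracy.

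Several questions remain open. Our bounds do not grow with the condition number. The proof of Proposition \ref{prop-residual} pays a constant factor in accuracy per pass for not knowing the order, so a bound of the accelerated form would need a different treatment of adaptivity. For memory between $n^{1+\delta}$ and $n^{2-\delta}$ there is a gap between $\sqrt{\log(1/\eps)}$ and $\log(1/\eps)$ passes. Theorem \ref{thm-regression} uses noise of the same size as the target error, and we obtain exactly consistent equations only in the square case. Finally, neither theorem gives more than $O(\log n)$ passes. To our knowledge, no substantially larger bound is known for any explicit problem in this model when the output fits in memory.

\appendix
\section{Proof of Lemma \ref{lem-two}}
\label{app}

We track $L^2$ norms of likelihoods of the unknown vector, in the spirit of \cite{Raz,SSV}. Integrals in $\theta$ are over the uniform probability measure on the unit sphere of $\R^N$. Let $\gamma$ be the law of a $d\times N$ matrix $Z$ with independent $N(0,1/d)$ entries, and let $\gamma_\theta$ be the law of $Z(I-\theta\theta^\top)$. For a bounded Borel function $h\ge0$ of such matrices, put $\cT h(\theta)=\int h\,d\gamma_\theta$.

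\paragraph{Step 1: an $L^2$ bound.} We use the inequality of Busemann and Straus \cite{BS} and Grinberg \cite{Gri}, which Gardner \cite{Gar} extended to bounded Borel sets. It states that if $K\subset\R^N$ is such a set, $1\le p\le N-1$, and $F$ is a uniformly random $p$-dimensional subspace, then
\[
\E\operatorname{vol}_p(K\cap F)^N\le\frac{v_p^N}{v_N^p}\operatorname{vol}_N(K)^p,
\]
where $v_p$ is the volume of the unit ball of $\R^p$.

Let $g\ge0$ be a bounded Borel function on the sphere, and let $\bar g(F)$ be its mean over the unit sphere of $F$. Apply the inequality with $p=d+1$ and $K=\{s\theta:0\le s\le g(\theta)^{1/p}\}$. Since $N/p\le2$, we get
\[
\big(\E\,\bar g(F)^N\big)^{1/N}\le\|g\|_{N/p}\le\|g\|_2 .
\]

Now draw $\theta$ uniformly and then $Z\sim\gamma_\theta$. By rotation invariance, $\ker Z$ is a uniformly random $p$-dimensional subspace, and given $Z$ the vector $\theta$ is uniform on its unit sphere. Suppose $0\le h\le H$, and let $\alpha=\int\cT h\,d\theta=\E h(Z)$. H\"older's inequality gives
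\[
\int g\,\cT h\,d\theta=\E\big[h(Z)\,\bar g(\ker Z)\big]\le\big(\E h(Z)^{N/(N-1)}\big)^{(N-1)/N}\|g\|_2\le H^{1/N}\alpha^{1-1/N}\|g\|_2 .
\]
The choice $g=\cT h$ yields
\begin{equation}\label{app-L2}
\int(\cT h)^2\,d\theta\le H^{2/N}\alpha^{2-2/N}.
\end{equation}

\paragraph{Step 2: a change of measure.} Let $h_i$ be the continuous density of the law of $B_i$ with respect to $\gamma$, multiplied by $\one\{\|B_i\|\le7\}$. Then
\begin{equation}\label{app-H}
h_i\le H:=(n/d)^{dN/2}e^{49d^2/2},\qquad \cT h_i\le H_0:=(n/d)^{d/2}.
\end{equation}
The first bound follows from $\|B_i\|_F^2\le49d$. For the second, the density factors into a function of $B_i\theta$ and a function of the restriction of $B_i$ to $\theta^\perp$. The first factor is at most $H_0$ at the origin, and the second has integral one under $\gamma_\theta$.

Define a finite measure on triples $(\theta,B_1,B_2)$ by
\[
d\Q=h_1(B_1)\,h_2(B_2)\,d\gamma_\theta(B_1)\,d\gamma_\theta(B_2)\,d\theta .
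\]
The two laws $\gamma\otimes\gamma$ and $\int\gamma_\theta\otimes\gamma_\theta\,d\theta$ of $B$ are invariant under right multiplication by orthogonal matrices. Each is therefore determined by the law of $BB^\top$, which is Wishart with $N$ and $N-1$ degrees of freedom respectively. Comparing the Wishart densities shows that the second law has density $\zeta^{-1}\det(BB^\top)^{-1/2}$ with respect to the first, where
\[
\zeta=\prod_{i=2}^N\E\frac{\sqrt d}{\chi_i}\le\prod_{i=2}^N2\sqrt{\frac di}\le\frac{(4d)^d}{\sqrt{(2d)!}}\le(2e)^d .
\]
When $\|B\|\le7$, this density is at least $(98e)^{-d}\ge e^{-6d}$. Under $\Q$, the kernel of $B$ is almost everywhere the line $\R\theta$. So the probability $p_*$ in the lemma satisfies
\begin{equation}\label{app-change}
p_*\le e^{6d}\,\Q(\mathcal G),\qquad \mathcal G=\{\dist(\theta,\R\hat u)\le\eps\}.
\end{equation}

\paragraph{Step 3: the effect of one message.} The inputs that produce a given list $\pi$ of the first $s$ messages form a product set $\mathcal A_1\times\mathcal A_2$. A message changes only the factor of the party that sends it. Put
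\[
u_\pi=\cT(h_1\one_{\mathcal A_1}),\quad v_\pi=\cT(h_2\one_{\mathcal A_2}),\quad \alpha_\pi=\int u_\pi\,d\theta,\quad\beta_\pi=\int v_\pi\,d\theta .
\]
Under $\Q$, the pair $(\pi,\theta)$ has density $u_\pi(\theta)v_\pi(\theta)$. Lists with $\alpha_\pi\beta_\pi=0$ have measure zero, and we omit them. The product sets for lists of length $s$ partition the inputs, so \eqref{app-H} gives
\[
\alpha_\pi,\beta_\pi\le H_0,\qquad \sum_\pi\alpha_\pi\beta_\pi\le H_0^2 .
\]
Let $U_s=u_\pi(\theta)/\alpha_\pi$ and $V_s=v_\pi(\theta)/\beta_\pi$, evaluated at the actual first $s$ messages. Both are positive $\Q$-almost everywhere. Define
\[
Z_0=V_0,\qquad Z_s=U_s/V_s\quad(s\text{ odd}),\qquad Z_s=V_s/U_s\quad(s\ge2\text{ even}),
\]
and let $\Lambda=H_0^2(H2^{Rw})^{2/N}$. For odd $s$, we use \eqref{app-L2}, concavity, and the fact that there are at most $2^{Rw}$ lists:
\[
\int Z_s\,d\Q\le\sum_\pi\frac{\beta_\pi}{\alpha_\pi}\int u_\pi^2\,d\theta\le(HH_0)^{2/N}\sum_\pi(\alpha_\pi\beta_\pi)^{1-2/N}\le\Lambda .
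\]
The same bound holds for even $s\ge2$ by symmetry. Also $\int Z_0\,d\Q\le H_0^2\le\Lambda$, by \eqref{app-H}.

\paragraph{Step 4: conclusion.} For fixed $\hat u\ne0$, the set of $\theta$ with $\dist(\theta,\R\hat u)\le\eps$ has measure
\[
\int_0^\eps\frac{s^{N-2}\,ds}{\sqrt{1-s^2}}\Big/\int_0^1\frac{s^{N-2}\,ds}{\sqrt{1-s^2}}\le\eps^{N-1}=\eps^{2d}.
\]
For $\hat u=0$ the set is empty. Hence $Z_*=\eps^{-2d}\one_{\mathcal G}/(U_RV_R)$ satisfies
\[
\int Z_*\,d\Q\le\sum_\pi\alpha_\pi\beta_\pi\le\Lambda .
\]
We have $V_s=V_{s-1}$ for odd $s$ and $U_s=U_{s-1}$ for even $s$. The ratios therefore telescope to $U_R=Z_0\cdots Z_{R-1}$ and $V_R=Z_0\cdots Z_R$. It follows that
\[
\eps^{-2d}\one_{\mathcal G}=Z_*\,(Z_0\cdots Z_{R-1})(Z_0\cdots Z_R)
\]
is a product of $2R+2$ functions, each with integral at most $\Lambda$. Taking $(2R+2)$-th roots and applying H\"older's inequality gives $\Q(\mathcal G)\le\Lambda\,\eps^{d/(R+1)}$. Finally, $\Lambda\le(n/d)^{2d}e^{25d}2^{Rw/d}$, and the lemma follows from \eqref{app-change}. \qed

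\end{document}
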